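\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\def\bA{{\bf A}}
\def\bC{{\bf C}}
\def\fM{\mathfrak{M}}
\def\fd{\mathfrak{d}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cU{\mathcal{U}}
\def\Ga{\mathbb{G}_a}
\def\Gm{\mathbb{G}_m}
\def\acl{{\rm acl}}
\def\Lie{{\rm Lie}\,}

\begin{document}

\title{Higher order Fourier analysis of algebraic relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an inverse theorem, of every order, in which correlation is replaced by algebraic dependence. Suppose that complex valued functions on a cyclic group of prime order satisfy a polynomial equation on a positive proportion of the arithmetic progressions of a given length. Then, on the set where the equation constrains them, they are algebraic over approximate polynomials and over exponentials, Riemann theta functions and their logarithmic derivatives evaluated at approximate polynomials. The equation is arbitrary and nothing is assumed about the size of the values. The proof takes place on an ultraproduct, where fields take over the role of Szegedy's Fourier $\sigma$-algebras and higher order characters take values in commutative algebraic groups.
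\end{abstract}

\tableofcontents

\section{Introduction}

The inverse theory of the Gowers norms \cite{Gow} says that a bounded function with large $U_{d+1}$ norm correlates with a nilsequence. This was proved for cyclic groups by Green, Tao and Ziegler \cite{GTZ}, and recently for all finite abelian groups by Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS}. In Szegedy's ultraproduct formulation \cite{Sz}, the structured functions are those for which $f(x_0+\dots+x_d)$ is measurable with respect to functions that each omit one variable. His fundamental theorem builds them, one order at a time, from higher order characters.

A second kind of inverse theorem starts from an exact equation that holds often. For the linear equation $\sum_j(-1)^j\binom{m}{j}f(x+jt)=0$ this is the theory of approximate polynomials, which goes back to Freiman and Gowers. Manners \cite{Ma} showed that a real approximate polynomial on a cyclic group of prime order agrees with a nil-polynomial on a large set. For nonlinear equations, the theory of Elekes and Szab\'o \cite{ES,Hr,BB} finds an algebraic group when a variety meets a product set in nearly the largest possible number of points. That theory does not apply along progressions with four or more terms. There are only $N^2$ progressions in $\mathbb{Z}_N$, while a hypersurface in four variables may contain $N^3$ points of the product set. This leaves the following question.

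\begin{center}
{\bf Which functions satisfy an algebraic equation along many progressions?}
\end{center}

Polynomials and their exponentials are examples. So is the Riemann theta function
$$\vartheta(z;\tau)=\sum_{n\in\mathbb{Z}^g}\exp(\pi i\,n^T\tau n+2\pi i\,n^Tz)$$
along a generic line. Indeed, by the theorem of the cube, every $\vartheta(z+jw)$ is a rational function of $\vartheta(z)$, $\vartheta(z+w)$, $\vartheta(z+2w)$ and abelian functions of $z$ and $w$. Hence any $2g+4$ of these values are algebraically dependent. We show that these examples account for everything.

\subsection{The main theorem}

\begin{definition}
Let $E\subseteq\mathbb{Z}_N$. A function $p:E\to\mathbb{C}$ is {\bf polynomial of complexity $C$} if there are $d\leq C$ and functions $b_0,\dots,b_d$ on $\mathbb{Z}_N^{d+1}$, with $b_j$ independent of $x_j$, such that for every $x\in E$ the equation
$$p(x)=\sum_j b_j(x_0,\dots,x_d)$$
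holds for at least a $1/C$ fraction of the decompositions $x=x_0+\dots+x_d$.
\end{definition}

Bracket polynomials, such as $\alpha x\lfloor\beta x\rfloor$ for $0\leq x<N$, are examples. If $E$ is dense then the Cauchy--Schwarz inequality shows that the $(d+1)$-fold difference of $p$ vanishes on a positive proportion of all cubes. Thus $p$ is an approximate polynomial in the sense of \cite{Ma}.

\begin{definition}
A function $f:E\to\mathbb{C}$ is {\bf theta-algebraic of complexity $C$} if there are functions $h_1,\dots,h_r$ on $E$, with $r\leq C$, and a complex polynomial $\Phi$ of degree at most $C$ with the following properties.
\begin{enumerate}
\item Each $h_l$ has one of the forms
$$p,\qquad e^p,\qquad \vartheta(p_1,\dots,p_g;\tau),\qquad (\partial_i\log\vartheta)(p_1,\dots,p_g;\tau).$$
Here $g\leq C$, the matrix $\tau$ is constant, the functions $p,p_i$ are polynomial of complexity $C$, and the theta values are nonzero.
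\item For every $x\in E$ the polynomial $\Phi(\,\cdot\,,h_1(x),\dots,h_r(x))$ is nonzero and vanishes at $f(x)$.
\end{enumerate}
\end{definition}

\begin{theorem}[Inverse theorem for algebraic relations]\label{main}
For all $m\geq2$, $D\geq1$ and $\epsilon>0$ there is $C$ with the following property. Let $N$ be prime, let $f,f_1,\dots,f_m:\mathbb{Z}_N\to\mathbb{C}$, and let $P$ be a complex polynomial of degree at most $D$ in $m+1$ variables. Let $E$ be the set of those $x$ for which, for at least $\epsilon N$ values of $t$, the polynomial
$$P(\,\cdot\,,f_1(x+t),\dots,f_m(x+mt))$$
is nonzero and vanishes at $f(x)$. Then, apart from at most $\epsilon N$ points, $E$ is a union of at most $C$ sets on each of which $f$ is theta-algebraic of complexity $C$.
\end{theorem}

The paper has the following parts.

\bigskip

\noindent{\bf A fundamental theorem for fields:}~In Szegedy's definition we replace ``measurable'' by ``algebraic''. This gives a tower of fields $\cF_d$. We prove that each step is generated, up to algebraic closure, by characters with values in commutative algebraic groups (Theorem \ref{fund}).

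\bigskip

\noindent{\bf Theta functions:}~A character is polynomial up to an error of lower order. When the error comes from an abelian variety, we remove it by a theta function or by its logarithmic derivatives (Proposition \ref{integ}).

\bigskip

\noindent{\bf The structure of the tower:}~We show that every error can be reduced to this case. Consequently no further transcendental functions appear at any order (Theorem \ref{inf}).

\bigskip

\noindent{\bf Finite statements:}~We deduce a theorem on general algebraic addition laws (Theorem \ref{fin}), which contains Theorem \ref{main}.

\bigskip

\noindent{\bf Remarks:}~The plan of the tower and the use of perpendicularity come from \cite{Sz}. The first order case of Theorem \ref{fund} is close to Weierstrass's theorem on algebraic addition laws and to the group configuration theorem, as used in \cite{ES,Hr}. Our specializations are the coheirs of model theory. The use of K\"ahler differentials follows Ax \cite{Ax}, and Lemma \ref{dense} also uses the method of Skolem, Mahler and Lech. The proof gives no explicit bound for $C$, and we do not determine the best degree for the polynomials $p$.

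\section{Basics}

\subsection{Typical variables and specialization}

Let $\bA$ be an ultraproduct of groups $\mathbb{Z}_{N_i}$, where the primes $N_i$ tend to infinity, and let $\bC$ be the corresponding ultrapower of $\mathbb{C}$. The Loeb measure on $\bA^m$ is invariant under $GL_m(\mathbb{Q})$ and satisfies Fubini's theorem.

Fix a countable elementary submodel $\fM$ of the ultrapower of the set theoretic universe $V_{\omega+\omega}$, containing $\bA$ and the functions under study. Put $\Gamma=\bA\cap\fM$ and $k=\bC\cap\fM$. For $y\in\bA^m$ let $K(y)$ be the set of values $\eta(y)$ of the internal functions $\eta:\bA^m\to\bC$ that belong to $\fM$. The fields $k$ and $K(y)$ are countable and algebraically closed.

\begin{lemma}\label{coheir}
For almost every $(y,z)\in\bA^m\times\bA^n$ the following holds. If an internal set $S\in\fM$ contains $(y,z)$, then its fiber over $y$ has positive measure and meets $\Gamma^n$.
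\end{lemma}

\begin{proof}
There are countably many $S$, so we fix one. The points of $S$ in fibers of density less than $\epsilon$ have measure at most $\epsilon$. A random set of $r$ points misses any other given fiber with probability at most $(1-\epsilon)^r$. Hence some set of $r$ points meets all the other fibers, except over a set of measure at most $(1-\epsilon)^r$. By elementarity it can be chosen in $\Gamma^n$. Let $r\to\infty$ and then $\epsilon\to0$.
\end{proof}

The {\bf locus} of a point over a field is the smallest closed subvariety over that field which contains it. The point is {\bf generic} in its locus.

Call $y\in\bA^m$ {\bf typical} if each of its images under $GL_m(\mathbb{Q})$ has two properties. First, it satisfies Lemma \ref{coheir} for every division of the coordinates. Second, it lies in no null set of the form
\begin{equation}\label{null}
\{y\in S:\ \eta(y)\hbox{ is generic in }X\hbox{ over }k\},
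\end{equation}
where $S,\eta\in\fM$ and $X$ is a variety over $k$. These are countably many conditions. By Fubini's theorem almost every tuple extends to an infinite sequence whose initial segments are typical and linearly independent.

We fix such a sequence and let $M$ be its $\mathbb{Q}$-span. For a finite dimensional $V\subset M$ put $K_V=K(y)$, where $y$ is a basis of $V$, and put $K=\bigcup K_V$.

A {\bf projection} is an idempotent linear map $\pi:M\to M$ with finite dimensional kernel. We usually describe it only on a finite dimensional subspace. By {\bf data} we mean finitely many polynomial equations and inequations over $k$ between elements of $K$, together with finitely many memberships $g\in K_V$.

\begin{lemma}[Specialization]\label{spec}
Given a projection $\pi$ and data, there is a $k$-algebra homomorphism $s$, from the algebra generated by the elements in the data to $K$, that preserves the inequations. For every listed membership $g\in K_V$ it satisfies $s(g)\in K_{\pi V}$, and $s(g)=g$ if $V\subseteq\pi M$.
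\end{lemma}

\begin{proof}
Take a finite dimensional space containing $\ker\pi$ and all the data. Give it a basis $(y,z)$, where $y$ lies in $\pi M$ and $z$ is a basis of $\ker\pi$. Represent every element by a function in $\fM$, once for each of its memberships. Consider the inequations, the agreement of these representations, and a finite set of generators of the ideal of relations. They define a set in $\fM$ containing $(y,z)$. By Lemma \ref{coheir} we can replace $z$ by a vector over $\Gamma$.
\end{proof}

We call $s$ a {\bf specialization along $\pi$}. It is always understood to respect the finitely many facts in use. A family $\cA=(\cA_V)$ of subsets of $K_V$, or of $G(K_V)$, is {\bf stable} if it is increasing and has the following property: for every $\pi$ and $g\in\cA_V$, suitable data guarantee $s(g)\in\cA_{\pi V}$. We also write $\cA$ for $\bigcup\cA_V$. Algebraic groups are connected and commutative, and are defined over $k$ unless another field is named.

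\begin{lemma}\label{tools}
Let $\cA'\subseteq\cA$ be stable families of subgroups of $G(K)$, and let $\bar\cA_V$ be the image of $\cA_V$ in $\cA/\cA'$.
\begin{enumerate}
\item We have $\cA\cap G(K_V)=\cA_V$ and $\bar\cA_V\cap\bar\cA_{V'}=\bar\cA_{V\cap V'}$. In particular $K_V\cap K_{V'}=K_{V\cap V'}$.
\item Let $Z=U\oplus X_0\oplus\dots\oplus X_d$, and let $Z_j$ omit $X_j$. Then $\cA\cap\sum_jG(K_{Z_j})=\sum_j\cA_{Z_j}$.
\item Every vector in $K^r$ is a $K$-linear combination of its specializations along $\pi$ that respect given data.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, specialize along a projection that fixes $V$ and maps $V'$ into $V\cap V'$.

For part 2, let $s_j$ be successive specializations along the projections $Z\to Z_j$ that kill $X_j$. Put
$$\nabla=(1-s_d)\cdots(1-s_0).$$
If $g\in\cA_Z$ then $g-\nabla g\in\sum\cA_{Z_j}$. If $g\in\sum G(K_{Z_j})$ then $\nabla g=0$.

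For part 3, take a maximal independent set of such specializations. If the vector is outside their span then a certain minor is nonzero. A further specialization that preserves this minor contradicts maximality.
\end{proof}

\subsection{Splittings}

Let $x$ be a basis of $W\subset M$. A {\bf $d$-splitting} of $W$ is an equation $x=x_0+\dots+x_d$ in which all the entries of the tuples $x_j$ are jointly linearly independent. We denote it by its span $V=X_0\oplus\dots\oplus X_d$, where $X_j$ is the span of $x_j$. The {\bf face} $V_j$ omits $X_j$.

Two $d$-splittings $V,V'$ are {\bf transverse} if $V\cap V'=W$. In this case let $U$ be the span of the entries of the $x'_j-x_j$, and put
$$W_j=V_j\oplus U=V'_j\oplus U.$$
Then $V+V'=V\oplus U$, $V\cap W_j=V_j$ and $W\cap W_j=0$. The projection onto $V$ that kills $U$ maps $x'_j$ to $x_j$.

For a stable family $\cA$ of subgroups of $G(K)$ we define
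$$\cA^{(d)}_W=G(K_W)\cap\Bigl(\sum_jG(K_{V_j})+\cA_V\Bigr),\qquad \cA^+_W=\bigcup_d\cA^{(d)}_W.$$

\begin{lemma}\label{plus}
The groups $\cA^{(d)}_W$ do not depend on the splitting. They increase with $d$ and form a stable family. Moreover $(\cA^+)^+=\cA^+$.
\end{lemma}

\begin{proof}
Specialization transfers the defining relation between transverse splittings, and any two splittings are transverse to a third. A splitting can be refined, and it restricts to every subspace of $W$. This gives monotonicity in $d$ and in $W$.

For stability choose $x_1,\dots,x_d$ in $\pi M$, independent of $W+\pi W$, and specialize along $\pi$. Then specialize along a projection that fixes $\pi W$ and imposes on each of $x_1,\dots,x_d$ the linear relations of $\pi x$. The result is the required relation for a splitting of $\pi W$.

Finally let $a=\sum b_j+c$ with $c\in\cA_V^{(e)}$. An $e$-splitting $x_j=\sum_ix_{ji}$ of $V$ is also a splitting of $W$ into the parts $x_{ji}$. The face omitting $x_{ji}$ contains both $V_j$ and the $i$-th face of the splitting of $V$. So $a\in\cA^+_W$.
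\end{proof}

We record two consequences. Let $a=\sum b_j+c\in\cA^{(d)}_W$. If $a$ lies in a subgroup $G'$, then the $b_j$ and $c$ can be chosen in $G'$, because $a=(a-\nabla a)+\nabla c$ and $\nabla c=\nabla a$. Next, specialize the relation to a transverse splitting, subtract, and apply Lemma \ref{tools}. We get the {\bf comparison equation}
\begin{equation}\label{comp}
c-c'=\sum_j\beta_j,\qquad c\in\cA_V,\quad c'\in\cA_{V'},\quad\beta_j\in\cA_{W_j}.
\end{equation}

\subsection{The fields $\cF_d$ and perpendicularity}

Fix a stable family $\cB$ of algebraically closed fields containing $k$. Write $\acl$ for algebraic closure in $K$. For a $d$-splitting $V$ of $W$ let $C$ be the compositum $\cB_VK_{V_0}\cdots K_{V_d}$, and put
$$\cF_d(W)=K_W\cap\acl(C).$$
As in Lemma \ref{plus}, this is independent of the splitting, increasing in $d$, and stable. Note that $\cF_0=\cB$.

\begin{lemma}[Perpendicularity]\label{perp}
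The fields $K_W$ and $C$ are linearly disjoint over their intersection.
\end{lemma}

\begin{proof}
Let $\sum c_ig_i=0$ be a minimal relation with $g_i\in K_W$, $c_i\in C$ and $c_1=1$. Specializing to a transverse splitting gives $\sum c'_ig_i=0$. The difference is a shorter relation over $\cB_{V+V'}\prod K_{W_j}$. If it were nontrivial, we could specialize it back to a shorter nontrivial relation over $C$. Therefore $c_i=c'_i\in K_V\cap K_{V'}=K_W$.
\end{proof}

Let $\Omega=\Omega_{K/\cB}$ be the space of K\"ahler differentials. In characteristic zero, algebraic dependence is equivalent to linear dependence of differentials.

Let $\Omega_V^\circ$ be the $K_V$-span of $dK_V$ and let $\Omega_V$ be its $K$-span. By specialization, $K_V$ and $\cB$ are algebraically independent over $\cB_V$. Hence $\Omega_V^\circ=\Omega_{K_V/\cB_V}$ and $\Omega_V=K\otimes_{K_V}\Omega_V^\circ$. An equation between forms follows from finitely many data, so it can be specialized.

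Let $I_d(W)$ be the $K$-span of $d\cF_d(W)$. For a $d$-splitting with $d\geq1$ put
$$J_j=\sum_{i\neq j}\Omega_{V_i},\qquad J=\sum_{i<j}\Omega_{V_i\cap V_j}.$$

\begin{lemma}\label{forms}
\begin{enumerate}
\item If $Z,Z_1,\dots,Z_r$ are subsums of one direct sum, then $\Omega_Z\cap\sum\Omega_{Z_i}=\sum\Omega_{Z\cap Z_i}$. In particular $\bigcap J_j=J$.
\item $\Omega_W\cap\sum\Omega_{V_j}=I_d(W)$.
\item $\Omega_W\cap J_j=I_{d-1}(W)$ for every $j$.
\item Let $T\cap V=0$ and $J_j^T=\sum_{i\neq j}\Omega_{V_i+T}$. Then $\Omega_{W+T}\cap J_j^T$ is independent of $j$ and is spanned by elements of $\Omega^\circ_{W+T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, take forms in $\Omega_Z^\circ$ that are independent modulo $\sum\Omega_{Z\cap Z_i}$. A nontrivial relation between them modulo $\sum\Omega_{Z_i}$ would specialize, along the coordinate projection onto $Z$, to a nontrivial relation modulo $\sum\Omega_{Z\cap Z_i}$.

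Part 2 follows from Lemma \ref{perp}.

For part 3, merge $x_j$ with another part $x_l$. Every face of this $(d-1)$-splitting lies in some $V_i$ with $i\neq j$, which gives one inclusion. For the other, argue as in part 1 with the projection $x_j\mapsto0$, $x_l\mapsto x_l+x_j$, and use part 2 for $d-1$.

All of this, including Lemma \ref{perp}, remains valid when $T$ is added to every space and is fixed by every projection. This gives part 4.
\end{proof}

\subsection{Facts on algebraic groups}

We use the standard theory of abelian varieties and theta functions \cite{BL}. We also use the following facts over an algebraically closed field $F$ of characteristic zero.

\begin{itemize}
\item A group with no nonzero abelian quotient is $\Gm^r\times\Ga^s$. This follows from Chevalley's theorem.
\item Every closed form $\omega\in\Omega_{F'/F}$ equals $a^*\xi$ for some group $G$ over $F$, some $a\in G(F')$ and some invariant form $\xi$. This is the generalized Albanese map \cite{FW}.
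\item The universal vector extension $A^\natural$ of an abelian variety $A$ is an exact functor of $A$. It satisfies $H^0(A^\natural,\cO)=F$ and $H^1(A^\natural,\cO)=0$; see \cite{La}. In particular no proper subgroup of $A^\natural$ maps onto $A$.
\end{itemize}

\begin{lemma}\label{ax}
Let $G$ and $\xi$ be defined over $F$, and suppose that $a^*\xi=0$ in $\Omega_{F'/F}$. Translate the locus of $a$ so that it contains $0$. Then $\xi$ vanishes on the subgroup $H$ that it generates.
\end{lemma}

\begin{proof}
Let $X$ be the translated locus. For large $n$ the sum map $X^n\to H$ is dominant, and it pulls $\xi$ back to zero.
\end{proof}

The largest connected subgroup on which given invariant forms vanish is unique. So it is defined over every algebraically closed field over which the group and the forms are defined.

\section{The fundamental theorem}

\subsection{Flat forms}

Fix $d\geq1$ and put
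$$E_d(W)=I_d(W)/I_{d-1}(W),\qquad\Xi_j=\Omega_{V_j}/(\Omega_{V_j}\cap J).$$
By Lemma \ref{forms} we have $(\sum\Omega_{V_j})/J=\bigoplus\Xi_j$, and each of the resulting maps $E_d(W)\to\Xi_j$ is injective.

We call $\omega\in\Omega_W^\circ$ {\bf flat} if $\omega\in\sum\Omega^\circ_{V_j}+J$. As in Lemma \ref{plus}, flatness does not depend on the splitting, and it persists when $W$ is enlarged.

\begin{proposition}\label{flat}
\begin{enumerate}
\item The flat forms span $E_d(W)$ over $K$.
\item Flat forms that are $K$-dependent in $E_d(W)$ are $k$-dependent there.
\item Every flat form lies in $\sum\Omega^\circ_{V_j}+I_{d-1}(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Let $y$ be an independent tuple of the same length as $x$, whose span $Y$ meets $V$ trivially. Let $T$ be the span of $t=x-y$. Replacing any one $x_j$ by $x_j-t$ gives a splitting of $Y$. Its $j$-th face is $V_j$, and its other faces lie in the spaces $V_i+T$. Put $I=\Omega_{W+T}\cap J^T_j$, which does not depend on $j$.

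We claim that
\begin{equation}\label{transport}
I_d(W)+I=I_d(Y)+I.
\end{equation}
Let $\omega\in I_d(W)$, and write $\omega\equiv\sum c_l\alpha_l$ modulo $J_0$, with $\alpha_l\in\Omega^\circ_{V_0}$. Specialize along the projection that sends $x_0$ to $x_0-t$ and fixes $x_1,\dots,x_d$. We obtain forms $s(\omega)\in I_d(Y)$ with $s(\omega)\equiv\sum s(c_l)\alpha_l$ modulo $J_0^T$. By Lemma \ref{tools}(3), a linear combination of them is congruent to $\omega$ modulo $J_0^T$. The difference lies in $\Omega_{W+T}$, and so in $I$. By symmetry (\ref{transport}) follows.

Now let $\omega'\in I_d(Y)\cap\Omega_Y^\circ$. By (\ref{transport}) and Lemma \ref{forms}(4), it is congruent modulo $I$ to a form
$$\omega''=\sum c_i\omega_i,\qquad \omega_i\in I_d(W)\cap\Omega_W^\circ,\quad c_i\in K_{W+Y}.$$
The forms $\omega''$ span $E_d(W)$, since $\Omega_W\cap I=I_{d-1}(W)$.

The $j$-th splitting of $Y$ spans $V_j+Y$. It gives $\alpha_j\in K_{V_j+Y}\,\Omega^\circ_{V_j}$ with $\omega'-\alpha_j\in J^T_j$. Then $\omega''-\alpha_j\in\Omega_V\cap J_j^T=J_j$ for every $j$. Specialize these relations along the projection that fixes $V$ and kills $Y$. We get $s(\omega'')\in\Omega_W^\circ$, $s(\alpha_j)\in\Omega^\circ_{V_j}$ and
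$$s(\omega'')-\sum s(\alpha_j)\in\bigcap J_j=J.$$
So $s(\omega'')$ is flat. By Lemma \ref{tools}(3), $\omega''$ is a linear combination of such forms.

2. Take a minimal relation with one coefficient equal to $1$. Its image in $\Xi_j$ is a minimal relation between vectors defined over $K_{V_j}$. Hence the coefficients lie in $\bigcap K_{V_j}=k$.

3. We first show that $I_d(V)\cap\sum\Omega_{V_j}=\sum I_d(V_j)$. Let $\omega=\sum_{j\geq r}\alpha_j$ lie in $I_d(V)$, with $\alpha_j\in\Omega_{V_j}$. Its specializations along the projection killing $X_r$ lie in $I_d(V_r)$. Apply Lemma \ref{tools}(3) to the coefficients of $\alpha_r$ in a basis of $\Omega^\circ_{V_r}$. It shows that subtracting a linear combination of these specializations removes the term $\alpha_r$. The claim follows by induction.

By part 1, a flat form on $W$ is therefore a $K$-linear combination, in $E_d(V)$, of flat forms on the faces. By part 2, applied to $V$, the coefficients can be taken in $k$.
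\end{proof}

\subsection{Higher order characters}

\begin{definition}
A {\bf $d$-th order character} of $W$ with values in $G$ is a point $a\in G(K_W)$ such that
$$a\in\sum_jG(K_{V_j})+G(\cF_{d-1}(V))$$
for a $d$-splitting $V$.
\end{definition}

\begin{theorem}[Fundamental theorem]\label{fund}
Let $d\geq1$ and $F=\cF_{d-1}(W)$.
\begin{enumerate}
\item The locus over $F$ of a $d$-th order character is a coset of a subgroup defined over $k$.
\item The field $\cF_d(W)$ is the algebraic closure of the field generated over $F$ by the coordinates of the $d$-th order characters.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $I_{d-1}(V)\subseteq J$. To see this, apply Lemma \ref{forms}(3) to a $d$-splitting of $V$. Then specialize along the projection onto $V$ that sends the $j$-th part of each vector to its component in $X_j$. Consequently, if $a$ is a character, then $a^*\xi$ is flat for every invariant form $\xi$ over $k$. In particular the coordinates of $a$ lie in $\cF_d(W)$.

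1. Consider the $k$-space of those $\xi$ for which $a^*\xi$ vanishes in $E_d(W)$. Let $r$ be its dimension, and let $G'$ be the largest connected subgroup that it annihilates. By Lemma \ref{ax} the locus lies in a coset of $G'$. By Proposition \ref{flat}(2) the locus has dimension $\dim G-r\geq\dim G'$. So it is the whole coset.

2. By Proposition \ref{flat}(1) it is enough to write every nonzero flat class as $a^*\xi$ with $a$ a character. Put
$$L=\acl\Bigl(\cB\prod_{i<j}K_{V_i\cap V_j}\Bigr),\qquad L_j=\acl\Bigl(\cB_{V_j}\prod_{i\neq j}K_{V_i\cap V_j}\Bigr).$$
Then $\Omega_{K/L}=\Omega/J$. This space contains $K\otimes\Omega_{K_W/F}$ and the direct sum of the spaces $\Xi_j=K\otimes\Omega_{K_{V_j}/L_j}$. Flatness says that
$$\omega=\alpha_0+\dots+\alpha_d,\qquad\omega\in\Omega_{K_W/F},\quad\alpha_j\in\Omega_{K_{V_j}/L_j}.$$

{\it The forms are closed.} We have $d\omega=\sum d\alpha_j$. Suppose that $d\alpha_j\neq0$. Contracting with a suitable functional that vanishes on the other $\Xi_i$ gives a nonzero vector of $\Xi_j$ in the image of $\Omega_W$. This contradicts Lemma \ref{forms}(3). So all the forms are closed.

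Write $\omega=a^*\xi$ and $\alpha_j=b_j^*\xi_j$, with groups $G$ over $F$ and $G_j$ over $L_j$. By translating and passing to subgroups and quotients we arrange two things. Each locus contains $0$ and generates its group. Each form vanishes on no subgroup of positive dimension. Both properties persist over $L$, and the $b_j$ are algebraically independent from each other over $L$.

{\it The groups are isogenous.} Apply Lemma \ref{ax} to $(a,b_0,\dots,b_d)$ and $\xi-\sum\xi_j$. The resulting subgroup maps onto $\prod G_j$, and its kernel is finite because $\xi$ vanishes on it. Hence there are $n\geq1$ and homomorphisms $\phi_j:G_j\to G$ over $L$ with
$$na-\sum\phi_j(b_j)\in G(L),\qquad\phi_j^*\xi=n\xi_j.$$
The second equation shows that $\phi_j$ has finite kernel. If an invariant form $\xi'$ vanishes on $\phi_j(G_j)$, then $a^*\xi'$ lies in $\bigoplus_{i\neq j}\Xi_i$. It is therefore zero by Lemma \ref{forms}(3), and $\xi'=0$ by Lemma \ref{ax}. So $\phi_j$ is an isogeny.

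{\it The groups are constant.} Specialize $\phi_0$ along the projection that fixes $W$ and kills $V_0$. We get a pair $(G^0,\xi^0)$ over $k$ and an isogeny $G^0\to G$ over $K$ that pulls $\xi$ back to a nonzero rational multiple of $\xi^0$. There are then isogenies of the same kind from $G^0$ to every $G_j$. By the Nullstellensatz such isogenies exist over $F$ and over $L_j$, respectively.

The fields $K_W$ and $K_{V_j}$ are algebraically closed, so we can lift and divide points. Thus we may assume that all the pairs are $(G^0,\xi^0)$. Lemma \ref{ax} now gives $a-\sum b_j\in G^0(L)$.

It follows that $a^*\xi'$ is flat for every invariant form $\xi'$ over $k$. Apply the operator $\nabla$ of the splitting $V$ to $a$ and to the relations of Proposition \ref{flat}(3). We get $(\nabla a)^*\xi'\in I_{d-1}(V)$ for all $\xi'$, so $\nabla a\in G^0(\cF_{d-1}(V))$. Since $a-\nabla a\in\sum G^0(K_{V_j})$, the point $a$ is a character.
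\end{proof}

\section{Polynomial points and theta functions}

\subsection{Polynomial points}

A point $a\in G(K_W)$ is {\bf polynomial} if $a\in\sum G(K_{V_j})$ for some splitting. Thus the polynomial points form the stable family $0^+$. For $G=\Ga$ we denote this family by $R$. We have
\begin{equation}\label{module}
K_W\cap\sum_jR\cdot K_{V_j}=R_W.
\end{equation}
Indeed, by specialization the coefficients can be taken in $R_V$, and then the refined splitting in the proof of Lemma \ref{plus} applies. In particular $R_W$ is a $k$-algebra.

Images of polynomial points under internal homomorphisms in $\fM$ are polynomial. So are their preimages under isogenies.

Let $G$ be $\Gm$, an abelian variety $A$, or $A^\natural$. The exponential map of $G$ belongs to $\fM$. So does a logarithm, with values in a fundamental strip or over a fundamental parallelepiped. The quantity $\log(a+b)-\log a-\log b$ takes finitely many values, all defined over $k$. Hence logarithms of polynomial points have coordinates in $R$.

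Using a linear section $\Lie A\to\Lie A^\natural$, we see that a polynomial point of $A(K_W)$ has a polynomial lift in $A^\natural(K_W)$. Two such lifts differ by a vector with coordinates in $R_W$.

\begin{lemma}\label{dense}
Let $a\in A(K)$ be a polynomial point whose image in no nonzero quotient of $A$ is defined over $k$. Then every polynomial lift $\tilde a$ is generic in $A^\natural$ over $k(R)$. Consequently the locus over $k$ of any polynomial point of an abelian variety is a coset.
\end{lemma}

\begin{proof}
Let $p\in R^r$, let $H=A^\natural\times\Ga^r$, and let $X\subseteq H$ be the locus of $(\tilde a,p)$ over $k$. We must show that $X$ is the product of $A^\natural$ and the locus of $p$.

Write $(\tilde a,p)=\eta(x)$ with $\eta\in\fM$. Consider the set of $(x_0,\dots,x_d)$ at which the identity witnessing polynomiality holds and $\eta(\sum x_j)$ is generic in $X$. It has positive measure by (\ref{null}). By the multidimensional Szemer\'edi theorem \cite{FK} and the usual averaging, for every $n_*$ it contains the whole grid
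$$\{(x_j+n_jt)_j:\ |n_j|\leq n_*\}$$
for a positive measure of $(x_0,\dots,x_d,t)$.

For such a grid, the $(d+1)$-fold difference of $n\mapsto\eta(\sum x_j+nt)$ vanishes for $|n|<n_*$. For almost every grid, the values at $0$ and at any $n\neq0$ are algebraically independent from each other over $k$, by Lemma \ref{coheir}. By saturation there is therefore a sequence
$$h(n)=\sum_{i\leq d}\binom ni h_i\in X(\bC)\qquad(n\in\mathbb{Z})$$
such that $h(0)$ and $h(n)$ are independent generic points of $X$ for all $n\neq0$.

Choose a finitely generated ring over which $H$ is a smooth group scheme and over which $X$ and the $h_i$ are defined. Embed it into the ring $\mathbb{Z}_\ell$ of $\ell$-adic integers for some prime $\ell$; see \cite{Ca}. The group $H(\mathbb{Z}_\ell)$ is compact. So for a sufficiently divisible $n_0$ we have
$$h(n_0n)=h(0)+\exp P(n),$$
where $P$ is a polynomial with values in the Lie algebra. By continuity the formal arc $(\tilde a(u),p(u))=h(0)+\exp P(u)$ lies in $X$. Its component $p(u)$ is a polynomial in $u$.

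Let $F=\overline{\mathbb{Q}}_\ell$. We claim that $\tilde a(u)$ is generic in $A^\natural$ over $F(u)$. For an invariant form $\xi$, the Lie derivative of $\tilde a(u)^*\xi$ along $d/du$ is the differential of a polynomial in $u$. So it vanishes in $\Omega_{F((u))/F(u)}$. A minimal linear relation between these forms, with one coefficient equal to $1$, therefore has coefficients in $F$.

If the claim fails, then Lemma \ref{ax} shows that $\tilde a(u)$ is algebraic over $F(u)$ modulo a proper subgroup defined over $F$. This subgroup does not map onto $A$. Hence the image of $\tilde a(u)$ in some nonzero quotient $A'$ of $A$ is algebraic over $F(u)$.

The invariant forms of $A'$ then pull back to exact holomorphic forms on a complete curve, and such forms are zero. So $P$ has zero image in $\Lie A'$, and $h(0)$ and $h(n_0)$ have the same image in $A'$. Every quotient of $A$ is defined over $k$. By independence the common image is a $k$-point, contrary to the hypothesis.

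Thus $X$ contains $A^\natural\times\{p(u)\}$, and hence $A^\natural\times\{p(0)\}$. Since $p(0)$ is generic in the locus of $p$, the first statement follows. For the second, translate the locus to contain $0$ and pass to the abelian subvariety it generates.
\end{proof}

\subsection{The theta field}

Let $\Theta_W$ be the algebraic closure of the field generated over $k$ by all
$$p,\qquad e^p,\qquad\vartheta(p_1,\dots,p_g;\tau),\qquad(\partial_i\log\vartheta)(p_1,\dots,p_g;\tau).$$
Here $p,p_i\in R_W$, the genus $g$ is finite, $\tau$ has entries in $k$, and the theta values are nonzero.

Let $B_W$ be the field generated by the coordinates of the polynomial points of abelian varieties over $K_W$. Let $\cU_W$ be the ring generated by $R_W$ and the values $g(\tilde a)$. Here $\tilde a\in A^\natural(K_W)$ is polynomial, and $g$ is regular over an open subset of $A$ that contains the image of $\tilde a$. Both families are stable.

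Write $\cO_A$ for the coordinate ring of the generic fiber of $A^\natural\to A$. By Lemma \ref{dense}, any finite subset of $B_W$ lies in a field $k(a)=k(A)$, where $a$ is a generic polynomial point of some $A$. Likewise any finite subset of $\cU_W$ lies in a ring $R_W\otimes_k\cO_A$, embedded into $K$ by evaluation at a polynomial lift of such a point. A change of lift is a translation along the fibers by a vector over $R_W$, and it preserves this ring.

\begin{lemma}\label{theta}
We have $B_W\subseteq\cU_W\subseteq\Theta_W$. Let $a\in A(K_W)$ be a generic polynomial point and let $\theta_D\in\fM$ be a meromorphic theta function of a divisor $D$ over $k$. Then $\theta_D(\log a)\in\Theta_W$.
\end{lemma}

\begin{proof}
After an isogeny $A$ is principally polarized, with a period matrix $\tau$ over $k$. The rational functions below have poles bounded by fixed divisors, and degree at most one on the fibers of $A^\natural$. So the classical statements about them transfer to $k$ by \L o\'s's theorem and elementarity.

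By Lefschetz's theorem $k(A)$ is generated by the functions
$$\vartheta(z+u)\vartheta(z+v)\vartheta(z-u-v)/\vartheta(z)^3.$$
The group $A^\natural$ is the quotient of the $(z,w)$-space by the periods $(m+\tau n,-2\pi in)$. The ring $\cO_A$ is generated over $k(A)$ by the functions $w_i-\partial_i\log\vartheta(z)$. The logarithm $(z,w)$ of a polynomial point has coordinates in $R_W$. This proves the first statement.

The rational N\'eron--Severi group is spanned by pullbacks of the theta divisor under endomorphisms. Differences of its translates give all of ${\rm Pic}^0$. So a power of $\theta_D$ is a product of a rational function, the exponential of a quadratic polynomial, and factors $\vartheta(\psi z+u)^{\pm1}$. This proves the second statement.
\end{proof}

\subsection{Errors that come from abelian varieties}

Put $\Lambda=(B^\times)^+$, computed in $\Gm$.

\begin{proposition}\label{integ}
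\begin{enumerate}
\item If $G$ is an abelian variety then $G(B)^+=G(B)$.
\item $\Lambda_W\subseteq\Theta_W$.
\item $\cU^+=\cU$, computed in $\Ga$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. A rational map between abelian varieties is a translate of a homomorphism. So $G(B)$ is the family of polynomial points, and Lemma \ref{plus} applies.

For parts 2 and 3, let $a$ be the given element and consider its comparison equation (\ref{comp}). We first place all its terms on one abelian variety.

For $S\subseteq\{0,\dots,d\}$ put $Z_S=U\oplus\bigoplus_{i\in S}X_i$. For a simple abelian variety $A_0$, let $P_S$ be the group of its polynomial points over $K_{Z_S}$, modulo $A_0(k)$. It is a vector space over ${\rm End}(A_0)\otimes\mathbb{Q}$. Choose a complement of $\sum_{T\subsetneq S}P_T$ in each $P_S$. These complements are independent: given a relation, specialize onto $Z_S$ for a maximal $S$ that occurs in it. By Lemma \ref{dense}, linearly independent points are jointly generic.

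We use finitely many of these points, divided by a suitable integer. This gives an abelian variety $A=\prod_SA^S$ with a generic polynomial point $g=(g^S)$, and abelian subvarieties
$$H_V,\qquad H_{V'},\qquad H_j=\prod_{S\ni j}A^S.$$
The images of $g$ modulo these subvarieties are defined over $K_V$, $K_{V'}$ and $K_{W_j}$. The terms $c$, $c'$ and $\beta_j$ are expressed through the respective images.

Put $H_W=H_V+H_{V'}$. By Lemma \ref{tools}(1), the image $g_W$ of $g$ in $A_W=A/H_W$ is defined over $K_W$. Similarly its image $g_j$ in $A/(H_V+H_j)$ is defined over $K_{V_j}$, and $H_W+H_j=A$.

2. Here (\ref{comp}) reads $c/c'=\prod\beta_j$ in $k(A)$. Every component of the divisor of $c$ is $H_V$-invariant and also occurs in the divisor of $c'$ or of some $\beta_j$. So it is invariant under $H_W$ or under $H_V+H_j$. Therefore $c$ is a product of pullbacks of theta functions $\theta_D$ on $A_W$ and $\theta_{D_j}$ on $A/(H_V+H_j)$, and the exponential of a quadratic polynomial.

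Evaluate this identity at $\log g$. The projections of $\log g$ differ from $\log g_W$ and $\log g_j$ by periods. These periods are polynomial, and so are their coordinates in a basis of the lattice. The factors of automorphy are exponentials of polynomials in these quantities. Hence
$$c=e^p\,\theta_D(\log g_W)\prod_j\theta_{D_j}(\log g_j)\qquad\hbox{with }p\in R.$$
By Lemma \ref{plus}, $a/\theta_D(\log g_W)$ is a polynomial point of $\Gm$. So it is the exponential of an element of $R_W$. Lemma \ref{theta} gives $a\in\Theta_W$.

3. Choose a polynomial lift $\tilde g$ whose images modulo $H_W^\natural$, $H_V^\natural$ and $H_{V'}^\natural$ are defined over $K_W$, $K_V$ and $K_{V'}$. To do this, choose the three lifts in this order, correcting them by vectors over $R$, and use $H_W=H_V+H_{V'}$.

By Lemma \ref{dense}, equation (\ref{comp}) is an identity in $R\otimes\cO_A$. Expand it in a $k$-basis of $R$ that contains bases of $R_W$, $R_V$ and $R_{V'}$. For every basis element $r$ we get an identity
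$$c_r-c'_r=\sum_j\beta_{j,r}$$
of rational functions on $A^\natural$. Its terms are invariant under $H_V^\natural$, $H_{V'}^\natural$ and $H_j^\natural$. For the rest of the proof ``invariant'' means invariant under $H_W^\natural$.

Let $\partial_j\in\Lie H_j^\natural$ and $D=\partial_0\cdots\partial_d$. Then $Dc_r=Dc'_r$ is invariant. An invariant prime divisor $Y$ is not preserved by any $H_j^\natural$. So we can choose all the $\partial_j$ transversal to $Y$, and then $D$ increases the order of every pole along $Y$. For $h\in H_W^\natural$ the function $c_r(\cdot+h)-c_r$ is killed by $D$. It therefore has no pole along any invariant divisor.

Every other polar component of $c_r$ is preserved by some $H_j^\natural$, and so contains no coset of $H_W^\natural$. Hence the $H_W^\natural$-translates of the complement of these components cover $A^\natural$. On this cover the translates of $c_r$ define a global invariant principal part. It descends to $A_W^\natural$. Since $H^1(A_W^\natural,\cO)=0$, it is the principal part of a function $e_r\in\cO_{A_W}$.

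If $r\notin R_W$ then $c_r$ or $c'_r$ is zero. In that case $c_r$ has no invariant polar component, and we take $e_r=0$. Thus $e=\sum re_r(\tilde g)$ lies in $\cU_W$.

Put $\phi=c_r-e_r$. For every choice of the $\partial_j$, the function $D\phi$ is invariant and has no invariant polar component. So it is regular, and hence constant.

Use linear coordinates on $\Lie A^\natural$ adapted to the product $\prod A^S$, centered at a $k$-point where $\phi$ is regular. Since $D\phi$ is always constant, each monomial in the Taylor series of $\phi$ has degree at most $d+1$ in the coordinates of some $H_j^\natural$. Let $T_j$ be the Taylor truncation at degree $d+1$ in these coordinates. Then $\prod(1-T_j)\phi=0$.

So $\phi$ is a finite sum of terms, each a polynomial in the coordinates times an element of some $\cO_{A/H_j}$. Evaluating at $\log\tilde g$ gives $c-e\in\sum R\cdot K_{W_j}$. Specializing onto $V$ we get $a-e\in\sum R\cdot K_{V_j}$. By (\ref{module}), $a-e\in R_W$.
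\end{proof}

\section{The structure of the tower}

The goal of this section is the following theorem.

\begin{theorem}\label{inf}
If $f\in K_W$ is algebraic over $K_{V_0}\cdots K_{V_d}$ for some splitting of $W$, then $f\in\Theta_W$.
\end{theorem}

From now on $\cB_W=\acl(B_W)$. The fields $\cF_d$ are formed over this family, and we put $\cF_{-1}=B$.

Let $\Lambda^d$ be the group of $d$-th order $\Gm$-characters that lie in $\Lambda$. Put $Q^0=0$. For $d\geq1$ let $Q^d$ be the $k$-space of $d$-th order $\Ga$-characters that lie in $B[Q^1,\dots,Q^{d-1}]^+$. These families are stable. By Proposition \ref{integ}(3) and induction, $Q^d_W\subseteq\cU_W$. So $B_W$, $\Lambda^d_W$ and $Q^d_W$ all lie in $\Theta_W$, and Theorem \ref{inf} follows from the first part of the next proposition.

\begin{proposition}\label{tower}
For all $d\geq1$ and all $W$ the following hold.
\begin{enumerate}
\item $\cF_d(W)$ is algebraic over $\cF_{d-1}(W)(\Lambda^d_W,Q^d_W)$.
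\item $Q^d\cap\cF_{d-1}\subseteq B[Q^1,\dots,Q^{d-1}]$.
\end{enumerate}
\end{proposition}

Write $\bar Q^d$ for the image of $Q^d$ in $K/\cF_{d-1}$. Write $\bar\Lambda^d$ for the $\mathbb{Q}$-span of the image of $\Lambda^d$ in $K^\times/\cF_{d-1}^\times$. By Theorem \ref{fund}(1), representatives of bases of these two spaces are jointly algebraically independent over $\cF_{d-1}$.

\subsection{Removable pairs}

We call a pair $\cA'\subseteq\cA$ of stable families {\bf removable} if for every $W$
$$\cA^+_W=\cA_W+\cA'^+_W\qquad\hbox{and}\qquad\cA_W\cap\cA'^+_W=\cA'_W.$$
This relation is transitive.

We say that the pair {\bf has retractions} if the following holds. Let $V,V'$ be transverse splittings of $W$. For each $Z\in\{W,V,V',W_0,\dots,W_d\}$ let a finite subset of $\bar\cA_Z$ be given. Then there are a subgroup $\cD\subseteq\cA/\cA'$, subgroups $\cD_Z\subseteq\cD\cap\bar\cA_Z$ containing the given sets, a subgroup $\cD_W\subseteq\cD^0\subseteq\cD$, and endomorphisms $\rho_V,\rho_{W_0},\dots,\rho_{W_d}$ of $\cD$ such that:
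\begin{itemize}
\item each endomorphism preserves all the groups $\cD_Z$;
\item $\rho_Z$ is the identity on $\cD_Z$;
\item $\rho_V(\cD_{V'})\subseteq\cD^0$ and $\rho_{W_j}(\cD^0)=0$.
\end{itemize}

\begin{lemma}\label{remove}
A pair that has retractions is removable.
\end{lemma}

\begin{proof}
Put $\Pi=\prod_j(1-\rho_{W_j})$. This operator kills every $\cD_{W_j}$ and is the identity on $\cD^0$.

Let $a\in\cA^+_W$, and read (\ref{comp}) in $\cA/\cA'$. Then $e=\Pi c=\Pi c'$ lies in $\bar\cA_V\cap\bar\cA_{V'}=\bar\cA_W$. Applying $\rho_V$ gives $c=\rho_Vc'+\sum\rho_V\beta_j$. Applying $\Pi$ to this gives $e=\rho_Vc'$. So $c-e\in\sum\bar\cA_{W_j}$. Lift $e$ to $\cA_W$ and specialize onto $V$. We find that $a-e\in\cA'^+_W$.

If $a\in\cA_W\cap\cA'^+_W$, then its class lies in $\sum\bar\cA_{W_j}$ by Lemma \ref{tools}(2). So $\Pi$ both fixes and kills it.
\end{proof}

\subsection{Construction of retractions}

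For a subgroup $\cA'$ we denote by ${\rm sat}\,\cA'$ the group of elements that have a positive multiple in $\cA'$. Throughout, $G$ is $\Ga$, $\Gm$ or an abelian variety.

\begin{lemma}\label{galois}
The pair ${\rm sat}\,G(B)\subseteq G(\cB)$ has retractions. They are $k$-linear if $G=\Ga$.
\end{lemma}

\begin{proof}
The quotient is a $\mathbb{Q}$-vector space. Take it for $\cD$, and take $\cD_Z=\bar\cA_Z$. Let $\rho_Z$ be the average over ${\rm Gal}(\cB/B\cB_Z)$, and let $\cD^0$ be the $\mathbb{Q}$-span of $G(B\cB_W)$. Every field $\cB_{Z'}$ is preserved by ${\rm Gal}(\cB/B)$.

Specialization onto $V'$ gives $\cB_{V'}\cap B\cB_V\subseteq B\cB_W$. Hence $\rho_V(\cD_{V'})\subseteq\cD^0$. Specialization onto $W$ gives $\cB_W\cap B\cB_{W_j}=B_W$. So ${\rm Gal}(\cB/B\cB_{W_j})$ maps onto ${\rm Gal}(B\cB_W/B)$, and $\rho_{W_j}(\cD^0)=0$.
\end{proof}

\begin{lemma}\label{puiseux}
Suppose that Proposition \ref{tower}(1) holds at level $e\geq1$. Then the pairs
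$$\cF_{e-1}[Q^e]\subseteq\cF_e,\qquad{\rm sat}(\cF_{e-1}^\times\Lambda^e)\subseteq\cF_e^\times,\qquad G(\cF_{e-1})\subseteq G(\cF_e)$$
have retractions. They are taken in $\Ga$, in $\Gm$ and in an abelian variety $G$, respectively. In the first case the retractions are $k$-linear.
\end{lemma}

\begin{proof}
Put $F=\cF_{e-1}$. Take finite dimensional subspaces $X\subseteq\bar\Lambda^e$ and $Y\subseteq\bar Q^e$, with bases represented by elements $t_i$ and $q_i$. Put $L=\acl\,F(t,q)$. Let $X_Z=X\cap\bar\Lambda^e_Z$ and $Y_Z=Y\cap\bar Q^e_Z$.

Let $L_Z\subseteq L$ be the algebraic closure of the field generated over $\cF_{e-1}(Z)$ by representatives, in $K_Z$, of bases of $X_Z$ and $Y_Z$. We choose $X$ and $Y$ so large that the given elements lie in the groups $G(L_Z)$.

The rational combinations of the $t_i\partial/\partial t_i$ will be called Euler derivations. The $k$-combinations of the $\partial/\partial q_i$ will be called vector derivations. They commute and preserve every $L_Z$. Let $\fd_Z$ consist of the derivations of each type that annihilate $X_Z$ and $Y_Z$. By Lemma \ref{tools}(1) we have, for each type separately,
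\begin{equation}\label{der}
\fd_V+\fd_{V'}=\fd_W,\qquad\fd_W+\fd_{W_j}=\hbox{all derivations of that type}.
\end{equation}

Let $D\neq0$ be one of these derivations. In the Euler case choose a monomial $y$, with rational exponents, such that $Dy=y$. In the vector case choose a linear form $y$ in the $q_i$ such that $Dy=1$. Embed $L$ into the field of Puiseux series in $u$ over $L$, fixing $\ker D$ and sending $y$ to $uy$ or to $y+u^{-1}$, respectively.

This embedding commutes with all the derivations, acting on coefficients, because it does so on generators. It maps $L_Z$ to series over $L_Z$, because these form an algebraically closed field. On the image, $D$ acts as $u\,d/du$ or as $d/d(u^{-1})$, respectively.

Define a homomorphism $r_D:G(L)\to G(L)$, and the notion of a {\bf $D$-trivial} point $g$, by the following table.
\begin{center}
\begin{tabular}{l|l|l|l}
$G$ & $r_D$ & trivial, Euler $D$ & trivial, vector $D$\\ \hline
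$\Ga$ & constant coefficient & $Dg=0$ & $D^ng=0$ for some $n$\\
$\Gm$ & leading coefficient & $Dg\in\mathbb{Q}g$ & $Dg=0$\\
abelian & limit at $u=0$ & $g\in G(\ker D)$ & $g\in G(\ker D)$
\end{tabular}
\end{center}
Comparing coefficients shows that $r_Dg$ is $D$-trivial. If $g$ is $D'$-trivial for another derivation $D'$, then so is $r_Dg$. Moreover $r_D$ fixes $G(\ker D)$ and preserves each $G(L_Z)$.

The points that are trivial for all the derivations are, in the three cases, the elements of $F[q]$, the monomials in the $t_i$ with rational exponents and coefficients in $F^\times$, and the points of $G(F)$. By algebraic independence they are exactly the elements of $G(L)\cap\cA'$.

Let $\cD$ and $\cD_Z$ be the images of $G(L)$ and $G(L_Z)$. Let $\cD^0$ be the image of the $\fd_W$-trivial points. Let $\rho_Z$ be the composition of the maps $r_D$ over bases of the two parts of $\fd_Z$. The required properties follow from (\ref{der}).
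\end{proof}

\subsection{Proof of Proposition \ref{tower}}

We go by induction on $d$ and treat the three types of group in turn.

\medskip

\noindent{\it Abelian varieties.} Let $a$ be a $d$-th order character with values in an abelian variety $G$. Apply Lemma \ref{puiseux} for $e=d-1,\dots,1$, and then Lemma \ref{galois}. By Lemma \ref{remove}, a multiple of $a$ lies in $G(\cF_{d-1}(W))+G(B)^+_W$. By Proposition \ref{integ}(1), $a\in G(\cF_{d-1}(W))$.

By Theorem \ref{fund}(1), every character has a translate that is generic in a subgroup. This translate is a character with values in that subgroup. So the subgroup has no nonzero abelian quotient. By Theorem \ref{fund}(2), it remains to consider $\Gm$ and $\Ga$.

\medskip

\noindent{\it The group $\Gm$.} We have $\Lambda^e\subseteq(\cF_{e-1}^\times)^+$. So $(\cF_{e-1}^\times\Lambda^e)^+=(\cF_{e-1}^\times)^+$ by Lemma \ref{plus}. The same sequence of reductions shows that every $d$-th order character $a$ satisfies $a^n/g\in\Lambda_W$ for some $n\geq1$ and $g\in\cF_{d-1}(W)^\times$. This quotient is again a character, so it lies in $\Lambda^d_W$.

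\medskip

\noindent{\it The group $\Ga$.} For $-1\leq e\leq d-1$ put
$$P_e=\cF_e[Q^{e+1},\dots,Q^{d-1}].$$
We show that $P_{e-1}\subseteq P_e$ is removable for $0\leq e\leq d-1$.

By part 2 of the induction hypothesis, $P_e$ is a polynomial ring over $\cF_e$ in representatives of bases of $\bar Q^{e+1},\dots,\bar Q^{d-1}$. Likewise $P_{e-1}$ is the polynomial ring over $\cF_{e-1}[Q^e]$ in the same elements.

Order the multidegrees $n=(n_{d-1},\dots,n_{e+1})$ lexicographically. Let $\cA^{\leq n}$ be the sum of $P_{e-1}$ and the $\cF_e$-span of the products of elements of the $Q^i$ of multidegree at most $n$. Define $\cA^{<n}$ in the same way. These families are stable, and
$$\cA^{\leq n}/\cA^{<n}=\bigl(\cF_e/\cF_{e-1}[Q^e]\bigr)\otimes_k\bigotimes_{i>e}{\rm Sym}^{n_i}\bar Q^i.$$
The image of $\cA_Z^{\leq n}$ is the tensor product of the corresponding subspaces indexed by $Z$.

Tensor the retractions of Lemma \ref{puiseux}, or of Lemma \ref{galois} if $e=0$, with the identity on the other factors. This gives retractions for $\cA^{<n}\subseteq\cA^{\leq n}$. The lexicographic order is a well-order, so $P_{e-1}\subseteq P_e$ is removable.

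By transitivity the pair $B[Q^1,\dots,Q^{d-1}]\subseteq\cF_{d-1}$ is removable. The first half of removability shows that every $d$-th order $\Ga$-character lies in $\cF_{d-1}(W)+Q^d_W$. This completes the proof of part 1. The second half gives part 2. \hfill$\square$

\section{Finite statements}

\begin{theorem}\label{fin}
For all $d,r,D\geq1$ and $\epsilon>0$ there is $C$ with the following property. Let $N$ be prime and $f:\mathbb{Z}_N\to\mathbb{C}$. Let $g_1,\dots,g_r:\mathbb{Z}_N^{d+1}\to\mathbb{C}$ each be independent of one of the variables, and let $P$ be a complex polynomial of degree at most $D$. Let $E$ be the set of those $x$ for which, for at least an $\epsilon$ fraction of the decompositions $x=x_0+\dots+x_d$, the polynomial $P(\,\cdot\,,g_1,\dots,g_r)$ is nonzero and vanishes at $f(x)$. Then, apart from at most $\epsilon N$ points, $E$ is a union of at most $C$ sets on each of which $f$ is theta-algebraic of complexity $C$.
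\end{theorem}

\begin{proof}
Suppose that there is a counterexample for each $C=1,2,\dots$. Every function on a single point is theta-algebraic, so the primes tend to infinity. Take the ultraproduct, and let $\fM$ contain all the resulting objects.

By Fubini's theorem, almost every $x\in E$ has a decomposition at which the relation holds and which extends to a typical sequence. Let $W$ be the line spanned by $x$. Then $f(x)$ is algebraic over $K_{V_0}\cdots K_{V_d}$. By Theorem \ref{inf}, $f(x)\in\Theta_W$.

This membership is witnessed by finitely many objects in $\fM$. They are a polynomial $\Phi$, period matrices, functions $p$, and functions $b_j$ that express each $p(x)$ at a typical decomposition. By Lemma \ref{coheir}, each of these expressions holds for a positive proportion of the decompositions of $x$.

For each choice of these objects and of a rational lower bound on the proportions, the set of $x\in E$ at which all the conditions hold is internal. These countably many sets cover almost all of $E$. So finitely many of them cover all but measure $\epsilon/2$. By \L o\'s's theorem the conclusion holds, with one fixed $C$, on a set of indices belonging to the ultrafilter. This is a contradiction.
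\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $N>m$. Put
$$x=\sum_{j=1}^mx_j,\qquad t=-\sum_{j=1}^mx_j/j.$$
For fixed $x$, a uniformly random decomposition gives a uniformly random $t$, since $m\geq2$. The point $x+jt$ does not depend on $x_j$. Apply Theorem \ref{fin} with $d=m-1$ and $g_j=f_j(x+jt)$.
\end{proof}

\end{document}
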